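\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Fi}{\mathrm{F}_\infty}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Tb}{\overline{T}}
\renewcommand{\epsilon}{\varepsilon}

\title[Simple groups that act smoothly on no compact manifold]
{Finitely presented simple groups of homeomorphisms of the circle that act smoothly on no compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

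\begin{abstract}
We construct two infinite simple groups of type $\Fi$ that act faithfully on the circle by bi-Lipschitz homeomorphisms, and whose $C^1$-actions on compact manifolds of every dimension are trivial. The first contains Lodha's group $S$ and produces a nonamenable equivalence relation. The second is left orderable, hence torsion free, and so answers a question of Fisher and Silberman for actions by diffeomorphisms. The main tool is a fixed point theorem. It also shows that Thompson's group $F$ has no faithful real analytic or volume preserving $C^1$-action on a compact manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Thompson's group $T$ is finitely presented, infinite and simple, and Ghys and Sergiescu showed that it acts faithfully on the circle by $C^\infty$-diffeomorphisms \cite{GS}. Lodha enlarged $T$ to a finitely presented simple group $S$ of piecewise projective homeomorphisms which behaves quite differently \cite{Lodha}. All its $C^1$ and piecewise linear actions on the circle are trivial, and its orbit equivalence relation is nonamenable. Lodha and Zaremsky then proved that $S$ is of type $\Fi$, and recorded the absence of such actions on all connected one-manifolds \cite{LZ}. The obstruction to smoothness comes from \cite{BLT} and is specific to dimension one.

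Groups that act on no compact manifold have been found by using torsion. For example, a simple group containing $(\Z/p\Z)^\infty$ has no non-trivial action on a compact manifold \cite[\S4.1]{FS}. This cannot apply to a group that acts faithfully on the circle. For torsion free groups, the results known to us assume an invariant measure. Fisher and Silberman produced finitely presented torsion free groups without non-trivial smooth volume preserving actions \cite{FS}; see \cite{LeeMiller} for recent progress on measure preserving actions. They asked whether some finitely generated, or even finitely presented, torsion free group has no non-trivial action on any compact manifold, either by homeomorphisms or by diffeomorphisms \cite[\S4.2]{FS}.

We construct two groups $S^*$ and $Q^*$ for which the following holds.

\begin{thm}\label{main}
Let $\Gamma$ be either $S^*$ or $Q^*$.
\begin{enumerate}
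\item $\Gamma$ is an infinite simple group of type $\Fi$. In particular, it is finitely presented.
\item $\Gamma$ acts faithfully on the circle by bi-Lipschitz homeomorphisms, but:
\begin{enumerate}
\item[(i)] every action of $\Gamma$ by $C^1$-diffeomorphisms on a compact manifold, of any dimension, is trivial. More generally, a non-trivial $C^1$-action of $\Gamma$ on a connected manifold has no relatively compact orbit;
\item[(ii)] every $C^1$ or piecewise linear action of $\Gamma$ on the circle or the line is trivial.
\end{enumerate}
\item $S^*$ contains $S$, and its orbit equivalence relation on the circle is nonamenable with respect to the Lebesgue measure.
\item $Q^*$ acts faithfully on the line. Hence it is left orderable and torsion free.
\end{enumerate}
\end{thm}

So $S^*$ has all the properties in the main theorem of \cite{Lodha}, with the circle in (2.i) replaced by an arbitrary compact manifold, and $Q^*$ answers the question of Fisher and Silberman for diffeomorphisms. We know of no earlier example of a torsion free group, or of a group of homeomorphisms of the circle, with no faithful smooth action on any compact manifold. In (2.i) one cannot weaken $C^1$ to bi-Lipschitz. Nor can one drop compactness, since every finitely generated group is a group of deck transformations of a surface.

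The proof rests on a general fixed point theorem, Theorem \ref{fixed}. For Thompson's group $F$ it gives the following.

\begin{thm}\label{mainF}
Suppose that $F$ acts by $C^1$-diffeomorphisms on a connected manifold and preserves a nonempty compact set $K$. Then $F'$ fixes a point of $K$, and it fixes pointwise the support of every $F$-invariant probability measure on $K$. Consequently $F$ has no faithful action on a compact connected manifold by volume preserving $C^1$-diffeomorphisms, or by real analytic diffeomorphisms.
\end{thm}

In dimension $d$, we run random walks on $d+1$ commuting subgroups and find a direction in which all Lyapunov exponents vanish. In this direction there are exponentially many commuting conjugates of a given subgroup, and the conjugating maps have very small distortion. Two of these maps must nearly agree on a given finite set, and this forces commutators to have fixed points. Thurston's stability theorem then applies.

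Several ingredients have precedents. Passing to the common kernel of the Lyapunov functionals is an idea of Hurtado, used for $C^1$-actions by Brown, Damjanovi\'c and Zhang \cite{BDZ}. Hurtado, Kocsard and Rodr\'iguez Hertz play exponential growth against slow growth of derivatives by the pigeonhole principle \cite{HKR}. Lemma \ref{displace} is a local, quantitative form of the familiar displacement argument for commutators, as in \cite{BIP}.

Both groups are obtained by allowing breakpoints to accumulate periodically at finitely many points. This is how Belk, Hyde and Matucci built their simple group $T\mathcal A$ \cite{BHM}, to which our proof of (2.i) also applies. To make $Q^*$ torsion free we use the device of Hyde and Lodha \cite{HL}, in the form suggested there by Belk: we centralise a dilation whose slope is not allowed in the group.

We do not decide whether $S$ itself satisfies (2.i). What we can prove about $S$ is Corollary \ref{corS}.

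\section{Preliminaries}

Groups act on the left, $[f,g]=fgf^{-1}g^{-1}$, and $G'$ is the commutator subgroup of $G$. Manifolds are connected, have positive dimension, and may have boundary. Connectedness is no restriction in Theorem \ref{main}, because an infinite simple group preserves each component of a compact manifold.

\subsection{Thompson's groups and Thurston stability}

The group $F'$ is simple and consists of the elements of $F$ that are trivial near both ends of the interval \cite{CFP}. Let $\Tb$ be the group of piecewise linear homeomorphisms of $\R$ that commute with $t\mapsto t+1$, preserve $\Z[\frac12]$, and have dyadic breakpoints and slopes in $2^{\Z}$. It is a perfect central extension of $T$ by $\Z$ \cite{GS}. Since $T$ is finitely generated, infinite and simple, $\Tb$ is finitely generated and has no non-trivial finite quotient. Since $T$ is generated by torsion elements, $\Tb$ is generated by elements that have a nonzero power in the centre.

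\begin{lem}[Thurston \cite{Th}]\label{thurston}
Let $H$ be a finitely generated group with no non-trivial finite quotient. A $C^1$-action of $H$ on a manifold is trivial if it has a fixed point.
\end{lem}

\begin{proof}
Finitely generated linear groups are residually finite, so $H$ has trivial derivative at any fixed point $x$. Suppose that $x$ is a limit of points $x_n$ that are not fixed. In a chart, let $\delta_n$ be the largest displacement of $x_n$ by a generator. Along a subsequence, $g\mapsto (gx_n-x_n)/\delta_n$ converges to a nonzero homomorphism $H\to\R^d$. This is impossible, since $H$ is perfect. So the fixed set is open and closed.
\end{proof}

\subsection{Lyapunov exponents}

We need the following consequence of the Oseledets theorem for $\Z^k$-actions; see \cite[Part I, Theorem 2.4]{BRW}.

\begin{thm}\label{oseledets}
Let $\Z^k$ act ergodically on a probability space, preserving the measure. Let $A(v,\cdot)$, $v\in\Z^k$, be a measurable cocycle in $\mathrm{GL}_d(\R)$ such that each $A(v,\cdot)$ is bounded. There are linear functionals $\chi_1,\dots,\chi_d$ on $\R^k$ such that for each $v\in\Z^k$, almost everywhere,
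\[
\lim_{n\to\infty}\tfrac1n\log\max\big(\|A(nv,\cdot)\|,\|A(nv,\cdot)^{-1}\|\big)=\max_i|\chi_i(v)|.
\]
\end{thm}

\subsection{Finiteness properties}

Type $\Fi$ is preserved by group extensions and by ascending HNN extensions. By Brown's criterion, a group is of type $\Fi$ if it acts on a contractible complex with finitely many orbits of cells in each dimension and with cell stabilisers of type $\Fi$ \cite{Brown,Geo}.

Let $B\le G$ be groups of homeomorphisms of a Hausdorff space. A point $p$ is \emph{singular} for $g\in G$ if $g$ agrees with no element of $B$ on a neighbourhood of $p$. One calls $G$ a \emph{finite germ extension} of $B$ if the following hold: each $g\in G$ has finitely many singular points; $B$ is the set of elements with none; and if $p$ is singular for $g$, then $g$ agrees near $p$ with an element of $G$ whose only singular point is $p$.

\begin{thm}[{\cite[Theorem 2.1]{BHM}}]\label{germ}
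Let $G$ be a finite germ extension of $B$, and let $Y$ be the set of all singular points of elements of $G$. Suppose that $B$ has finitely many orbits on $Y^n$ for every $n$. Suppose also that for all finite sets $\Sigma\subseteq\Sigma'\subseteq Y$, the group of elements that fix $\Sigma'$ pointwise and have no singular point outside $\Sigma$ is of type $\Fi$. Then $G$ is of type $\Fi$.
\end{thm}

\subsection{Piecewise projective and piecewise affine maps}

We treat two cases in parallel. Each consists of a line with a countable dense subset $\cD$, and a set $\cP$ of increasing homeomorphisms between \emph{standard intervals}. These are the nondegenerate compact intervals with endpoints in $\cD$.

\emph{The projective case.} The line is the universal cover of $\R\cup\{\infty\}$, and $\cD$ is the preimage of $\Q\cup\{\infty\}$. Let $\Lambda$ be the group generated by $\PSL_2(\Z)$ and $a(t)=2t$. The stabiliser of $\infty$ in $\Lambda$ consists of the maps $t\mapsto 2^kt+c$ with $c\in\Z[\frac12]$. The members of $\cP$ have finitely many breakpoints, all in $\cD$, and their pieces are lifts of elements of $\Lambda$. We identify $\R$ with one of its lifts, so that $[-\infty,\infty]$ is a standard interval.

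\emph{The affine case.} The line is $\R$, and $\cD=\Z[\frac1{30}]$. The members of $\cP$ are piecewise linear with finitely many breakpoints, all in $\cD$, and with slopes in the multiplicative group $\langle 2,15\rangle$.

In both cases $\cP$ preserves $\cD$, and it is closed under composition, inversion, concatenation and restriction to standard intervals. Any two standard intervals are related by a member of $\cP$. In the projective case, subdivide them into the same number of \emph{Farey intervals}, that is, images of $[0,\infty]$ under lifts of elements of $\PSL_2(\Z)$. In the affine case their lengths are integer multiples of one element of $\cD$, so they are even related by a member of $\cP$ with slopes in $2^\Z$.

We write $G(I)$ for the group of members of $\cP$ that map $I$ onto itself. A homeomorphism between open intervals is \emph{regular} if its restrictions to standard intervals lie in $\cP$.

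\begin{lem}\label{base}
$G(I)$ is of type $\Fi$.
\end{lem}

\begin{proof}
The isomorphism type does not depend on $I$. In the affine case, $G([0,1])$ is one of the groups that Stein proved to be finitely presented and of type $\mathrm{FP}_\infty$ \cite{Stein}.

Consider the projective case. For a Farey interval $J$, let $y_J$ be the homeomorphism supported on $J$ that is conjugate, by a lift of an element of $\PSL_2(\Z)$, to the restriction of $a$ to $[0,\infty]$. Let $G_1(I)\le G(I)$ be generated by the piecewise $\PSL_2(\Z)$ elements and the $y_J$ with $J\subseteq I$. Then $G_1([0,\infty])$ is the Lodha--Moore group called $G$ in \cite{LM} and ${}_yG_y$ in \cite{LZ}. It is of type $\Fi$ \cite{LodhaF,LZ}. We show that $G_1(I)=G(I)$.

By iterating the relation $y_s=x_sy_{s0}y_{s10}^{-1}y_{s11}$ of \cite{LM} (written there for right actions), and the corresponding one for $y_s^{-1}$, we get
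\begin{equation}\label{expand}
y_J^{\pm1}=\Big(\prod_i y_{J_i}^{\pm1}\Big)\circ k ,
\end{equation}
where $k$ is piecewise $\PSL_2(\Z)$ and the $J_i$ form an arbitrarily fine Farey subdivision of $J$. Hence a piecewise $\PSL_2(\Z)$ map $k\colon I\to I'$ conjugates $G_1(I)$ to $G_1(I')$. So the maps $g\circ k$ with $g\in G_1(I')$ form a subset $\cP_1\subseteq\cP$ that is closed under composition, inversion and concatenation. It is closed under restriction by \eqref{expand}, since each point of $\cD\cap J$ is an endpoint in every fine enough subdivision. Finally, $\cP_1$ contains the restrictions of the lifts of the generators of $\Lambda$. Hence $\cP_1=\cP$, and so $G_1(I)=G(I)$.
\end{proof}

\section{The groups and their finiteness properties}

\subsection{Singular points}

Let $\cP^*$ be the set of increasing homeomorphisms $f$ between standard intervals that preserve $\cD$, are regular outside a finite subset of $\cD$, and satisfy the following condition on each side of each point $p$ of that subset.
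\begin{itemize}
\item \emph{Projective case.} Move $p$ and $f(p)$ to $\infty$ by elements of $\PSL_2(\Z)$. Then there are powers $m,n$ of $2$ such that $f(t+m)=f(t)+n$ for all large $|t|$ on that side.
\item \emph{Affine case.} $f(p+2t)-f(p)=2\big(f(p+t)-f(p)\big)$ for all small $|t|$ on that side.
\end{itemize}
Then $\cP\subset\cP^*$, and $\cP^*$ is closed under composition, inversion, concatenation and restriction. Both sets are invariant under the reflection $t\mapsto -t$, so what we prove for left endpoints also holds for right endpoints. Let $G^*(I)$ be the group of members of $\cP^*$ that map $I$ onto itself.

Members of $\cP^*$ are bi-Lipschitz. In the affine case they have finitely many slopes. In the projective case, near a singular point both $f'(t)$ and $f(t)/t$ are bounded away from $0$ and $\infty$, and so is the derivative $f'(t)t^2/f(t)^2$ in the coordinate $1/t$.

\begin{lem}\label{Tbar}
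Every $G^*(I)$ contains a copy of $\Tb$.
\end{lem}

\begin{proof}
It is enough to treat one interval. In the projective case $\Tb\le G^*([-\infty,\infty])$. In the affine case, let $\kappa\colon\R\to(0,1)$ be affine between consecutive integers, with $\kappa(-n)=2^{-n-1}$ and $\kappa(n)=1-2^{-n-1}$ for $n\geq0$. Then $\kappa\Tb\kappa^{-1}\le G^*([0,1])$.
\end{proof}

\subsection{Periodic homeomorphisms}

Let $\cQ$ be $\cP$ or $\cP^*$, and write $G_\cQ(I)$ for $G(I)$ or $G^*(I)$ accordingly. Let $\sigma$ be a fixed point free homeomorphism of an open interval $V$ that preserves $\cD\cap V$ and normalises $\cQ$ on $V$. Define $C_\cQ(\sigma)$ as the group of increasing homeomorphisms of $V$ that commute with $\sigma$ and whose restrictions to standard intervals lie in $\cQ$. Let $\overline C_\cQ(\sigma)$ be its image in the homeomorphism group of the circle $V/\langle\sigma\rangle$.

A standard interval $J\subset V$ is \emph{short} if $J\cap\sigma J=\emptyset$. In that case each $f\in G_\cQ(J)$ has a periodic extension $\hat f=\prod_{k\in\Z}\sigma^kf\sigma^{-k}$ in $C_\cQ(\sigma)$. Also, every member of $\cQ$ between short intervals extends to an element of $C_\cQ(\sigma)$: extend it to a fundamental domain by concatenation, and then periodically.

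\begin{lem}\label{periodic}
The elements $\hat f$ generate $C_\cQ(\sigma)$. If $G_\cQ(I)$ is of type $\Fi$, then so is $\overline C_\cQ(\sigma)$.
\end{lem}

\begin{proof}
We may assume that $\sigma x>x$. If $x<y<\sigma x$ are points of $\cD$, then both are interior to a short interval, so some $\hat f$ sends $x$ to $y$. Hence the subgroup $N$ generated by the $\hat f$ is transitive on $\cD\cap V$. Fix such $x$ and $y$, and let $g\in C_\cQ(\sigma)$. After multiplying by an element of $N$ we may assume that $g$ fixes $x$. After multiplying by some $\hat f$, with $f$ supported inside $(x,\sigma x)$, we may assume that it also fixes $y$. Then $g=\hat f_1\hat f_2$ with $f_1\in G_\cQ([x,y])$ and $f_2\in G_\cQ([y,\sigma x])$.

For the second claim, let $\overline C_\cQ(\sigma)$ act on the full simplex with vertex set $(\cD\cap V)/\langle\sigma\rangle$. By concatenation, it is transitive on the subsets of each finite size. The stabiliser of a $k$-element subset is an extension of $G_\cQ(I)^k$ by a cyclic group. Now apply Brown's criterion.
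\end{proof}

We can now define our groups.
\begin{itemize}
\item In the projective case, let $z$ generate the deck group of the universal cover, and put $S^*=\overline C_{\cP^*}(z)$.
\item In the affine case, let $z(t)=3t$ on $(0,\infty)$, and put $Q^*=\overline C_{\cP^*}(z)$.
\end{itemize}
Both act faithfully on a circle by bi-Lipschitz homeomorphisms. The elements of $S$ are piecewise in $\Lambda$ with rational breakpoints, so $S\le S^*$. In the affine case no non-trivial power of $z$ lies in $C_{\cP^*}(z)$, because no non-trivial power of $3$ lies in $\langle2,15\rangle$. Hence $Q^*\cong C_{\cP^*}(z)$ acts faithfully on $(0,\infty)$. This proves Theorem \ref{main}(4).

\subsection{Type $\Fi$}

We fix a model for the germs at a left endpoint. In the projective case put $U=\R$, $e=-\infty$ and $\tau(t)=t-1$. In the affine case put $U=(0,\infty)$, $e=0$ and $\tau(t)=t/2$. Let $R\le E$ be the groups of right-hand germs at $e$ of those members of $\cP$ and $\cP^*$, respectively, that fix $e$. Let $E_0$ be the centraliser of $\tau$ in $E$. Periodic extension identifies $E_0$ with $C_\cP(\tau)$. In the affine case $E=E_0$. In the projective case,
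\begin{equation}\label{Estructure}
a^{-1}E_0a\le E_0,\qquad E=\Big(\bigcup_{k\ge0}a^kE_0a^{-k}\Big)\rtimes\langle a\rangle .
\end{equation}
We use the letters $R$ and $E$ also for the corresponding groups at other endpoints. By concatenation, each germ in $E$ at one endpoint of $I$ belongs to an element of $G^*(I)$ that is regular in the interior and trivial near the other endpoint.

\begin{prop}\label{finfty}
The groups $G^*(I)$, $S^*$ and $Q^*$ are of type $\Fi$.
\end{prop}

\begin{proof}
Let $G(I;R_-,R_+)$ be the group of elements of $G^*(I)$ that are regular in the interior, and whose germs at the two ends lie in $R_-$ and $R_+$. We first show that it is of type $\Fi$ whenever $R_-,R_+\in\{R,E\}$. These groups do not depend on $I$ up to isomorphism. By Lemma \ref{base} and symmetry, it suffices to pass from $G(I;R,R_+)$ to $G(I;E,R_+)$. Take $I=[e,q]$ with $q\in U$.

Choose $w\in G(I)$ that is trivial near $q$ and equals $\tau$ on a standard interval $[e,p]$. Put $B_0=G([p,q];R,R_+)$, extended by the identity. Then $w^{-1}B_0w\le B_0$. The union of the groups $w^kB_0w^{-k}$ consists of all elements of $G(I;\langle\tau\rangle,R_+)$ with trivial germ at $e$. So $G(I;\langle\tau\rangle,R_+)$ is an ascending HNN extension of $B_0$, and it is of type $\Fi$.

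This group is normal in $G(I;E_0,R_+)$, with quotient $E_0/\langle\tau\rangle\cong\overline C_\cP(\tau)$. By Lemmas \ref{base} and \ref{periodic}, $G(I;E_0,R_+)$ is of type $\Fi$. This finishes the affine case. In the projective case, \eqref{Estructure} shows that $G(I;E,R_+)$ is an ascending HNN extension of $G(I;E_0,R_+)$. The stable letter is any element of $G(I)$ that has germ $a$ at $e$ and is trivial near $q$.

Now let $G^*(I)$ act on the interior of $I$. By concatenation, it is a finite germ extension of $B=G(I;E,E)$, and $B$ is transitive on increasing $n$-tuples of interior points of $\cD$. The group associated with $\Sigma\subseteq\Sigma'$ in Theorem \ref{germ} is a direct product of groups $G(J;R_-,R_+)$, one for each interval $J$ into which $\Sigma'$ cuts $I$. Here the germ group is $E$ at the points of $\Sigma\cup\partial I$, and $R$ at the other points of $\Sigma'$. So $G^*(I)$ is of type $\Fi$. By Lemma \ref{periodic}, so are $S^*$ and $Q^*$.
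\end{proof}

\section{Simplicity of $S^*$ and $Q^*$}

A \emph{character} of $\cQ\in\{\cP,\cP^*\}$ is a family of homomorphisms from the groups $G_\cQ(I)$ to one abelian group, which is invariant under conjugation by members of $\cQ$ and additive under concatenation.

\begin{lem}\label{affinechar}
In the affine case every character $\theta$ of $\cP$ vanishes.
\end{lem}

\begin{proof}
Call a member of $\cP$ \emph{binary} if its slopes lie in $2^\Z$. A binary element of $G(I)$ lies in a rescaled copy of $F$. So it lies in the commutator subgroup of such a copy on a larger interval, and $\theta$ vanishes on it.

For $f\colon I\to I'$ in $\cP$, put $\theta(f)=\theta(kf)$, where $k\colon I'\to I$ is binary. This does not depend on $k$. The extended function is additive under concatenation, and it is unchanged when $f$ is composed on either side with a binary map. An affine map $f$ is the concatenation of its two halves, and each half has the form $k_1fk_2$ with $k_1,k_2$ binary. Hence $\theta(f)=2\theta(f)$, that is, $\theta(f)=0$. Every member of $\cP$ is a concatenation of affine maps.
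\end{proof}

\begin{lem}\label{starchar}
In both cases every character $\varphi$ of $\cP^*$ vanishes.
\end{lem}

\begin{proof}
Take $I=[e,q]$, and let $w\in G(I)$ equal $\tau$ on $[e,p]$. Let $J\subset(e,p]$ be short for $\tau$, and let $f\in G(J)$. The product $f_\infty=\prod_{k\ge0}\tau^kf\tau^{-k}$ lies in $G^*(I)$ and satisfies $f_\infty=f\cdot wf_\infty w^{-1}$. So $\varphi(f)=0$. By invariance, $\varphi$ vanishes on $G(J)$ for every standard interval $J$.

It follows that if $f\in G^*(I)$ is singular only at $e$, then $\varphi(f)$ depends only on the germ of $f$ at $e$. This defines a homomorphism $\varphi_E$ on $E$ that vanishes on $R$. We claim that $\varphi_E=0$.

For $J\subset U$ short and $f\in G(J)$, put $\theta(f)=\varphi_E(\hat f)$. Members of $\cP$ between short intervals extend to elements of $E_0=C_\cP(\tau)$, so $\theta$ extends by conjugation to a character of $\cP$. In the affine case $\theta=0$ by Lemma \ref{affinechar}. In the projective case take $J\subset(0,1)$. Then $a^{-1}\hat fa=\hat f_1\hat f_2$, where $f_1$ and $f_2$ are $\cP$-conjugates of $f$ supported on $\frac12J$ and $\frac12J+\frac12$. So $\theta(f)=2\theta(f)$, and again $\theta=0$. By Lemma \ref{periodic}, $\varphi_E$ vanishes on $E_0$. Since $E_0$ and $R$ generate $E$, the claim follows. The same holds at right endpoints.

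Finally, let $f\in G^*(I)$ be arbitrary. After multiplying by an element of $G(I)$, we may assume that $f$ fixes its singular points. Then $f$ is a concatenation of maps that are singular only at the ends of their domains. Each of these is a product of two maps that are singular at one end at most. Hence $\varphi(f)=0$.
\end{proof}

\begin{prop}\label{simple}
$S^*$ and $Q^*$ are simple.
\end{prop}

\begin{proof}
Let $\Gamma$ be one of these groups. For $J$ short for $z$, identify $G^*(J)$ with a subgroup of $\Gamma$ by periodic extension. These subgroups are all conjugate, and they generate $\Gamma$ by Lemma \ref{periodic}.

Let $N$ be a normal subgroup containing some $g\neq1$. Choose a short interval $I$ whose image in the circle is moved off itself by $g$. For $f,h\in G^*(I)$ we have $[f,h]=[[f,g],h]\in N$. So $G^*(I)'\le N$.

Every member of $\cP^*$ between intervals in the interior of $I$ extends to an element of $G^*(I)$. So the abelianisation map of $G^*(I)$, restricted to the groups $G^*(J)$ with $J$ in the interior of $I$, extends by conjugation to a character of $\cP^*$. By Lemma \ref{starchar}, $G^*(J)\le G^*(I)'\le N$ for such $J$. Hence $N=\Gamma$.
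\end{proof}

Propositions \ref{finfty} and \ref{simple} prove Theorem \ref{main}(1).

\section{A fixed point theorem}

This section does not depend on the constructions above. Let $H$ be a finitely generated subgroup of a group $\Gamma$, and let $u_0,u_1\in\Gamma$. For a finite binary sequence $s=s_1\dots s_k$, possibly empty, put
\[
u_s=u_{s_1}\cdots u_{s_k},\qquad H_s=u_sHu_s^{-1}.
\]
We call $(H,u_0,u_1)$ a \emph{branching triple} if $H_s$ and $H_t$ commute elementwise whenever $s\ne t$.

The basic example is as follows. Let $\Gamma$ be a group of homeomorphisms of a line, and let $J,I_0,I_1$ be disjoint subintervals of an interval $I$. Suppose that $H$ is supported in $J$ and that $u_i(I)\subseteq I_i$. Then the intervals $u_s(J)$ are pairwise disjoint, so the triple is branching.

\begin{thm}\label{fixed}
Let $\Gamma=\Gamma_0\times\dots\times\Gamma_d$ act by $C^1$-diffeomorphisms on a manifold of dimension $d$, preserving a nonempty compact set $K$. Suppose that each $\Gamma_j$ contains a branching triple $(H^j,u^j_0,u^j_1)$. Let $Z$ be the set of points of $K$ that are fixed by $(H^j)'$ for at least one $j$. Then $Z$ is nonempty, and it has full measure for every $\Gamma$-invariant probability measure on $K$.
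\end{thm}

We fix a Riemannian metric, with distance $\rho$. Every element of $\Gamma$ is Lipschitz on $K$.

\subsection{Many commuting conjugates}

We say that $g\in\Gamma$ is \emph{$L$-tame} at $x\in K$ if, for all $y\in K$,
\begin{align*}
\rho(y,x)<1/L\ &\Longrightarrow\ \rho(gy,gx)\le L\rho(y,x),\\
\rho(y,gx)<1/L\ &\Longrightarrow\ \rho(g^{-1}y,x)\le L\rho(y,gx).
\end{align*}

\begin{lem}\label{displace}
For $f,h\in\Gamma$ there is a constant $C$ with the following property. Let $L\ge C$ and $x\in K$. Suppose that $g_1,\dots,g_N\in\Gamma$ are $L$-tame at each of the points $x,fx,hx,hfx$, and that $g_ifg_i^{-1}$ commutes with $g_lhg_l^{-1}$ whenever $i\neq l$. If $N>CL^{16d}$, then $\rho(fhx,hfx)\le C/L$.
\end{lem}

\begin{proof}
Let $\kappa\ge1$ be a Lipschitz constant for $f$ and $h$ on $K$. The set $K$ is covered by $O(L^{4d})$ sets of diameter at most $L^{-4}$. So if $C$ is large, two of the $g_i$, say $g_1$ and $g_2$, satisfy
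\[
\rho(g_1y,g_2y)\le L^{-4}\qquad\text{for all }y\in\{x,fx,hx,hfx\}.
\]
Put $k=g_2^{-1}g_1$ and $\tilde h=k^{-1}hk$. By hypothesis $\tilde h$ commutes with $f$.

Let $y\in\{x,fx\}$, and assume $L>2\kappa$. Tameness of $g_2$ at $y$ gives $\rho(ky,y)\le L^{-3}$, so $\rho(hky,hy)\le\kappa L^{-3}$. Tameness of $g_2$ at $hy$ then gives
\[
\rho(g_2hky,\,g_1hy)\le\kappa L^{-2}+L^{-4}\le2\kappa L^{-2}.
\]
Since $\tilde hy=g_1^{-1}(g_2hky)$, tameness of $g_1$ at $hy$ gives $\rho(\tilde hy,hy)\le2\kappa/L$. Finally $f\tilde hx=\tilde hfx$, so
\[
\rho(fhx,hfx)\le\rho(fhx,f\tilde hx)+\rho(\tilde hfx,hfx)\le2\kappa(\kappa+1)/L.\qedhere
\]
\end{proof}

\subsection{Commuting random walks}

Let $A_j$ be the alphabet consisting of $u_0^j$, $u^j_1$ and a nonempty finite symmetric generating set of $H^j$. Let $p_j$ be the probability measure on $A_j$ that gives mass $\frac14$ to each of $u_0^j,u_1^j$ and divides the remaining mass equally among the other letters. Put $\Omega_j=A_j^\Z$ and $\Omega=\prod_j\Omega_j$, and let $\mathbf P$ be the product measure on $\Omega$. We write $\omega=(\omega^j_n)$ for its points.

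Let $\Phi_j$ be the homeomorphism of $\Omega\times K$ that shifts the sequence $\omega^j$ one step to the left, keeps the other sequences, and sends $x$ to $\omega^j_0x$. These maps commute, so they define an action $v\mapsto\Phi^v$ of $\Z^{d+1}$. The $K$-coordinate of $\Phi^v(\omega,x)$ is $g_v(\omega)x$, for a cocycle $g_v(\omega)\in\Gamma$. The $\Gamma_j$-component of $g_v(\omega)$ depends only on $\omega^j$, and it equals $\omega^j_{v_j-1}\cdots\omega^j_0$ when $v_j>0$.

Let $\cB_j$ be the $\sigma$-algebra generated by $x$, the sequences $\omega^i$ with $i\ne j$, and the letters $\omega^j_n$ with $n<0$. Consider the following condition on a probability measure on $\Omega\times K$:
\begin{equation}\label{indep}
\text{for each $j$, the sequence $(\omega^j_n)_{n\ge0}$ has law $p_j^{\mathbf N}$ and is independent of $\cB_j$.}
\end{equation}
This condition is convex and closed in the weak topology. Let $\cM$ be the compact convex set of $\Z^{d+1}$-invariant probability measures that satisfy it.

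\begin{lem}\label{measures}
The set $\cM$ is nonempty, and its extreme points are ergodic. It contains $\mathbf P\times\lambda$ for each $\Gamma$-invariant probability measure $\lambda$ on $K$.
\end{lem}

\begin{proof}
The last assertion is clear. Let $x_0\in K$, and let $v$ have nonnegative entries. Under $\Phi^v_*(\mathbf P\times\delta_{x_0})$, the point $x$ is a function of letters with negative indices, so \eqref{indep} holds. Any limit of the averages of these measures over the cubes $\{0,\dots,n\}^{d+1}$ lies in $\cM$.

Let $\mu\in\cM$, let $W$ be an invariant set, and fix $j$. Approximate $W$ in measure by sets $W_n$ that depend on $\omega^j$ only through the letters $\omega^j_k$ with $|k|\le n$. The sets $\Phi_j^{n+1}(W_n)$ lie in $\cB_j$ and approximate $W$ equally well. So $W$ lies in every $\cB_j$, up to a null set. Therefore, if $0<\mu(W)<1$, the conditional measures on $W$ and on its complement lie in $\cM$, and $\mu$ is not extreme.
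\end{proof}

\begin{prop}\label{ergodic}
If $\mu\in\cM$ is ergodic, then there is an index $j$ such that $(H^j)'$ fixes $x$ for $\mu$-almost every $(\omega,x)$.
\end{prop}

\begin{proof}
{\bf Step 1: a direction with small exponents.} Put
\[
\ell_v(\omega,x)=1+\log\max\big(\|D_xg_v(\omega)\|,\|(D_xg_v(\omega))^{-1}\|\big)\ \ge 1 .
\]
Apply Theorem \ref{oseledets} to the derivative cocycle, written in a measurable orthonormal frame. By bounded convergence,
\[
\frac1n\int\ell_{nv}\,d\mu\longrightarrow\max_i|\chi_i(v)|.
\]
The $d$ functionals $\chi_i$ on $\R^{d+1}$ have a common nonzero null vector. Scale it so that one coordinate, say the $j$th, equals $1$. This index $j$ is fixed from now on.

Let $\epsilon>0$. Approximate the null vector by a rational vector, and take a large integer multiple. We obtain $v\in\Z^{d+1}$ with
\begin{equation}\label{small}
v_j>0,\qquad\int\ell_v\,d\mu\le\epsilon v_j .
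\end{equation}

{\bf Step 2: tameness.} The function $g_v$ takes finitely many values, and each is a $C^1$-diffeomorphism. So there is $r\in(0,1)$ such that, for all $\omega$ and all $x,y\in K$, the element $g=g_v(\omega)$ satisfies
\begin{align*}
\rho(y,x)<r\ &\Longrightarrow\ \rho(gy,gx)\le \exp(\ell_v(\omega,x))\,\rho(y,x),\\
\rho(y,gx)<r\ &\Longrightarrow\ \rho(g^{-1}y,x)\le \exp(\ell_v(\omega,x))\,\rho(y,gx).
\end{align*}
Compose these estimates along an orbit of $\Phi^v$. It follows that $g_{nv}(\omega)$ is $L$-tame at $x$ whenever
\[
L\ge r^{-1}\exp\sum_{k=0}^{n-1}\ell_v\big(\Phi^{kv}(\omega,x)\big).
\]
Put $m=nv_j$ and $L=r^{-1}\exp(m/(64d))$. By \eqref{small} and Markov's inequality, for every $n\geq1$,
\begin{equation}\label{markov}
\mu\{(\omega,x): g_{nv}(\omega)\text{ is not $L$-tame at }x\}\le64d\epsilon .
\end{equation}

{\bf Step 3: tameness at four points.} Write $\xi=(\omega^i)_{i\ne j}$ and $\alpha=(\omega^j_0,\dots,\omega^j_{m-1})$, and let $\nu$ be the law of $(x,\xi)$. By \eqref{indep}, the law of $((x,\xi),\alpha)$ is $\nu\times p_j^m$. The element $g_{nv}(\omega)$ depends only on $(\alpha,\xi)$. It has the form
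\[
g(\alpha,\xi)=\alpha_{m-1}\cdots\alpha_0\,c(\xi),\qquad c(\xi)\in\prod_{i\ne j}\Gamma_i .
\]

Let $\Gamma_j$ act on pairs by $b(x,\xi)=(bx,\xi)$. Invariance under $\Phi_j$ and \eqref{indep} give $\nu=\sum_{b\in A_j}p_j(b)\,b_*\nu$. Hence $b_*\nu\le p_j(b)^{-1}\nu$ for each letter $b$. So for each $b\in H^j$ there is a constant $C_b$, depending only on $b$, with $b_*\nu\le C_b\nu$.

Fix $f,h\in H^j$. By \eqref{markov}, the probability that $g(\alpha,\xi)$ is not $L$-tame at $bx$ is at most $64dC_b\epsilon$. Sum over $b\in\{1,f,h,hf\}$ and apply Markov's inequality again. We get a constant $C_1$, independent of $\epsilon$ and $n$, such that all $(x,\xi)$ outside a set of $\nu$-measure at most $C_1\epsilon$ have the following property:
\begin{equation}\label{good}
p_j^m\{\alpha: g(\alpha,\xi)\text{ is $L$-tame at }x,\ fx,\ hx\text{ and }hfx\}\ge\tfrac12 .
\end{equation}

{\bf Step 4: counting.} Delete the generators of $H^j$ from the word $\alpha_{m-1}\cdots\alpha_0$. What remains is $u^j_s$ for a binary sequence $s=s(\alpha)$. The group $H^j$ normalises every $H^j_t$, and $c(\xi)$ centralises $\Gamma_j$. So by induction on the length of the word,
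\[
g(\alpha,\xi)\,H^j\,g(\alpha,\xi)^{-1}=H^j_{s(\alpha)} .
\]
The length $k$ of $s(\alpha)$ is binomially distributed with parameters $m$ and $\frac12$. Given $k$, the sequence $s(\alpha)$ is uniformly distributed. So any given sequence has probability at most $\mathbf E(2^{-k})=(3/4)^m$.

Suppose that $(x,\xi)$ satisfies \eqref{good}. Then there are at least $\frac12(4/3)^m$ elements of $\Gamma$ that are $L$-tame at the four points and conjugate $H^j$ to pairwise commuting subgroups. On the other hand,
\[
L^{16d}=r^{-16d}\exp(m/4)\qquad\text{and}\qquad\exp(1/4)<4/3 .
\]
So for all large $n$, Lemma \ref{displace} applies to each such $(x,\xi)$ and gives $\rho(fhx,hfx)\le C/L$.

As $n\to\infty$ we have $L\to\infty$. Hence $\nu\{\rho(fhx,hfx)>\delta\}\le C_1\epsilon$ for every $\delta>0$. Since $\epsilon$ was arbitrary, $fhx=hfx$ almost everywhere. The group $H^j$ is countable, so almost every $x$ is fixed by all the commutators $f^{-1}h^{-1}fh$, and these generate $(H^j)'$.
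\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
The set $Z$ is closed, so the measures in $\cM$ that are supported on $\Omega\times Z$ form a closed convex set. By Lemma \ref{measures} and Proposition \ref{ergodic}, it contains the extreme points of $\cM$. By the Krein--Milman theorem it is all of $\cM$. Both assertions now follow from Lemma \ref{measures}.
\end{proof}

\section{$C^1$ and piecewise linear actions}

\subsection{Manifolds of arbitrary dimension}

\begin{proof}[Proof of Theorem \ref{main}(2.i)]
Suppose that $\Gamma$ acts by $C^1$-diffeomorphisms on a manifold of dimension $d$, and that some orbit has compact closure $K$. Choose $d+1$ disjoint standard intervals inside one short interval for $z$. The corresponding groups $G^*(\cdot)$ generate their direct product in $\Gamma$.

Each factor contains a branching triple with $H\cong\Tb$. Indeed, choose a standard interval $I$ in the interior of its support, and disjoint standard intervals $J,I_0,I_1$ in $I$. Take $H\le G^*(J)$ from Lemma \ref{Tbar}, and take elements $u_i$ of the factor with $u_i(I)=I_i$.

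Since $\Tb$ is perfect, Theorem \ref{fixed} shows that one of these copies of $\Tb$ has a fixed point. By Lemma \ref{thurston} it acts trivially. As $\Gamma$ is simple, the whole action is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainF}]
For a closed interval $J\subset(0,1)$ with dyadic endpoints, let $F(J)\cong F$ be the subgroup supported in $J$. These subgroups are all conjugate. As above, for any $n$ there are $n$ subgroups of $F$ with disjoint supports, the $i$th of which contains a branching triple with $H=F(J_i)$ for some $J_i$.

Take $n=d+1$, where $d$ is the dimension. By Theorem \ref{fixed}, one of the groups $F(J)'$ fixes a point of $K$. Hence each of them does. Since $F'$ is their directed union and $K$ is compact, $F'$ fixes a point of $K$.

Let $\lambda$ be an invariant probability measure on $K$, and let $n>d$ be arbitrary. Apply Theorem \ref{fixed} to each set of $d+1$ of the $n$ subgroups. Almost every point is then moved by at most $d$ of the groups $F(J_i)'$. The sets of points that these groups move all have the same measure, which is therefore at most $d/n$. So this measure is $0$, and $F'$ fixes the support of $\lambda$ pointwise. In particular $F'$ acts trivially if the manifold is compact and a volume is preserved.

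Finally, suppose that the action is real analytic and that $F'$ fixes $x$. The group $F'$ is simple. It is not linear, because it contains the finitely generated group $F$, which is not residually finite. For each $k$ the group of $k$-jets of diffeomorphisms at $x$ is linear. So every element of $F'$ has the same Taylor series at $x$ as the identity, and hence is the identity.
\end{proof}

\begin{cor}\label{corS}
An action of $S$ or of $T$ by $C^1$-diffeomorphisms on a compact manifold is trivial if it is real analytic, or if it preserves a probability measure.
\end{cor}

\begin{proof}
Both groups are finitely generated, infinite and simple, and they contain $F$. In the analytic case $F'$ acts trivially, so the whole group does. In the other case $F'$ acts trivially on the support of the measure, so the whole group does. Lemma \ref{thurston} then applies.
\end{proof}

\subsection{The circle and the line}

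\begin{proof}[Proof of Theorem \ref{main}(2.ii)]
By Lemma \ref{Tbar}, $\Gamma$ contains a direct product $H_0\times H_1\times H_2$ of copies of $\Tb$. We show that in any action of $\Gamma$ by homeomorphisms on the circle or the line, some $H_i$ has a fixed point. Such an action preserves orientation. We use standard facts from \cite{Ghys}.

First let $H_1\times H_2$ act on the circle. If $H_1$ has a finite orbit, then it has a fixed point. Otherwise it has a unique minimal set, which $H_2$ preserves. After collapsing the gaps of this set, we get a circle on which $H_2$ commutes with a minimal action. So the image of $H_2$ acts freely there, and it is abelian by H\"older's theorem. Since $H_2$ is perfect, this image is trivial. Hence $H_2$ preserves each fibre of the collapsing map, and it has a fixed point.

Now consider an action on the line, and let $\zeta$ generate the centre of $H_0$. Suppose that $\zeta$ fixes a point. This point is periodic for, and hence fixed by, every element that has a nonzero power in $\langle\zeta\rangle$. So $H_0$ fixes it. If $\zeta$ has no fixed point, then $H_1\times H_2$ acts on the circle $\R/\langle\zeta\rangle$, and one factor fixes a point there. This factor acts on the preimage of that point through $\langle\zeta\rangle$, and so it acts trivially on the preimage.

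If the action is $C^1$, the group $H_i$ with a fixed point acts trivially by Lemma \ref{thurston}. If the action is piecewise linear, the one-sided slopes at any fixed point define homomorphisms from $H_i$ to an abelian group, so they all equal $1$. As $H_i$ is finitely generated, its fixed set is open and closed, and again $H_i$ acts trivially. By simplicity, so does $\Gamma$.
\end{proof}

\section{Nonamenable equivalence relations}

The inclusion $S\le S^*$ is an inclusion of groups of homeomorphisms of $\R\cup\{\infty\}$. So the orbit equivalence relation of $S$ is contained in that of $S^*$. The former is nonamenable with respect to the Lebesgue measure \cite[Theorem 1.1(3)]{Lodha}, and amenability passes to subrelations \cite{KM}. This proves Theorem \ref{main}(3), and completes the proof of Theorem \ref{main}.

Properties (3) and (4) are not shared by the two groups. The group $S^*$ has torsion, since it contains $T$. The orbits of $Q^*$ on $(0,\infty)$ lie in the orbits of a countable group of affine maps, so its equivalence relation is amenable.

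\section{Open questions}

Theorem \ref{fixed} produces fixed points for subgroups of $S$ that are supported in proper arcs. However, every non-trivial finitely generated subgroup of this kind maps onto $\Z$, as its germs at an endpoint of its support show. So Lemma \ref{thurston} does not apply, and the following remains open.

\begin{question}
Does $S$ admit a non-trivial $C^1$-action on some compact manifold of dimension at least $2$?
\end{question}

By Corollary \ref{corS}, such an action would not be analytic and would have no invariant probability measure.

Our argument uses derivatives throughout, and our groups do act by homeomorphisms. So the other half of the question in \cite{FS} is not addressed here.

\begin{question}
Is there a non-trivial finitely generated torsion free group all of whose actions by homeomorphisms on compact manifolds are trivial?
\end{question}

\end{document}
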